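\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin = 1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\e}{\epsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bS}{\mathbf{S}}

\begin{document}

\title{Tur\'an's theorem and transference at the threshold in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
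\maketitle

\begin{abstract}
The K\L R conjecture and the known transference principles describe how the copies of a graph $H$ are distributed among the subgraphs of $G_{n,p}$ when $p$ is a large multiple of $n^{-1/m_2(H)}$. We prove a transference theorem that holds at $p = cn^{-1/m_2(H)}$ for every $c>0$ and every strictly balanced graph $H$ containing a cycle. It says that edge-colouring problems about copies of $H$ have limiting values, and that these agree with the values in a block model where the copies are placed independently. In particular, the relative size of the largest $H$-free subgraph converges, and the random Tur\'an theorem of Conlon and Gowers and of Schacht has a sharp threshold at $c^*n^{-1/m_2(H)}$ for a constant $c^*$. We give further applications to supersaturation, Ramsey multiplicity and enumeration.
\end{abstract}

\section{Introduction}

Write $\ex(G,H)$ for the largest number of edges in an $H$-free subgraph of $G$, and call $G$ $(H,\e)$-\emph{Tur\'an} if
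\[
\ex(G,H) < \left(1 - \frac{1}{\chi(H)-1} + \e\right) e(G).
\]
By the Erd\H{o}s--Stone theorem, large complete graphs have this property. Deciding how sparse a random graph can be while keeping it was for many years a central problem of probabilistic combinatorics. The answer involves the $2$-density
\[
m_2(H) = \max\left\{ \frac{e(H')-1}{v(H')-2} \colon H' \subseteq H,\ v(H') \ge 3 \right\}.
\]
A graph $H$ is \emph{strictly balanced} if all its proper subgraphs have smaller $2$-density; cliques and cycles are examples. The following theorem was proved by Conlon and Gowers~\cite{CG} for strictly balanced graphs and by Schacht~\cite{S} in general.

\begin{theorem} \label{thm:known}
Let $H$ be a graph containing a cycle and let $0<\e<1/(\chi(H)-1)$. There are constants $c,C>0$ such that $G_{n,p}$ is a.a.s.\ not $(H,\e)$-Tur\'an if $p \le cn^{-1/m_2(H)}$ and is a.a.s.\ $(H,\e)$-Tur\'an if $p \ge Cn^{-1/m_2(H)}$.
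\end{theorem}

Behind this result lies a general principle: when $C$ is large, the subgraphs of $G_{n,p}$ behave like dense graphs as far as copies of $H$ are concerned. One form of the principle is the conjecture of Kohayakawa, \L uczak and R\"odl~\cite{KLR}, proved in~\cite{BMS, ST}. Another is the counting lemma of Conlon, Gowers, Samotij and Schacht~\cite{CGSS}, which shows for strictly balanced $H$ that a regular partition of a subgraph determines its number of copies of $H$, up to an error that vanishes as $C \to \infty$.

None of these results describes what happens between $c$ and $C$, where the transition takes place. In that range a typical edge lies in a bounded number of copies of $H$. One can then destroy noticeably more copies than a regular partition would predict, so the counting lemma is false and dense graphs are the wrong model. It is not even clear that $\ex(G_{n,p},H)/e(G_{n,p})$ has a limit.

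There are sharp threshold results for related properties. The Ramsey property has a sharp threshold for cliques and cycles~\cite{FRRT, FKSS}, but those proofs allow its location to oscillate with $n$; see Conlon's survey~\cite{C} for this issue. The property that the largest $H$-free subgraphs are exactly $(\chi(H)-1)$-partite has, for suitable $H$, a sharp threshold with an explicit constant~\cite{HSZ}, but it lies a power of $\log n$ higher. At the critical density itself, Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS} and then Kwan and Pham~\cite{KP} found the logarithmic asymptotics of the probability that $G_{n,p}$ is $H$-free, the latter in the whole critical range. Such results give the expected number of $H$-free subgraphs, but not their typical number or the size of the largest. We prove the following.

\begin{theorem} \label{thm:turan}
Let $H$ be a strictly balanced graph containing a cycle. There is a continuous decreasing bijection $\pi_H \colon (0,\infty) \to \big(1 - \frac{1}{\chi(H)-1}, 1\big)$ such that if $pn^{1/m_2(H)} \to c \in (0,\infty)$, then
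\[
\frac{\ex(G_{n,p},H)}{e(G_{n,p})} \to \pi_H(c) \quad \text{in probability.}
\]
Consequently, for every $0<\e<1/(\chi(H)-1)$ there is a constant $c^* = c^*(H,\e)>0$ such that Theorem~\ref{thm:known} holds whenever $c<c^*<C$.
\end{theorem}

This will follow from a transference theorem, in which dense graphs are replaced by a different model. Imagine dividing the vertices of $G_{n,p}$ into $t$ equal parts and remembering, for each edge, only which two parts it joins. Formally, the \emph{block model} $B_{n,p,t}$ is a multigraph on $t$ vertices with an independent $\mathrm{Poisson}(pn^2/t^2)$ number of edges between each pair. Each copy of $H$ in this multigraph is declared \emph{active} with probability $(t/n)^{2e(H)-v(H)}$, which is the chance that its edges would really have fitted together. The essential point is that these declarations are independent. In $G_{n,p}$, we regard every copy of $H$ as active.

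Let $M = pn^2/2$. Given a colouring $\sigma$ of the edges of either model with $q$ colours, let $s(\sigma)$ be the vector that lists the number of edges of each colour and the number of active copies of each $q$-edge-coloured version of $H$, all divided by $M$. Call a function \emph{smooth} if its first and second derivatives are bounded and continuous. For a smooth function $f$, put
\[
Z(G) = \sum_{\sigma} \exp\big(M f(s(\sigma))\big).
\]
Our main theorem is as follows.

\begin{theorem} \label{thm:main}
Let $H$ be a strictly balanced graph containing a cycle, let $q$ be a positive integer, let $f$ be smooth and suppose that $pn^{1/m_2(H)} \to c \in (0,\infty)$. Then both limits in
\[
\Phi = \lim_{t \to \infty} \lim_{n \to \infty} \frac1M \EE \log Z(B_{n,p,t})
\]
exist, $\Phi$ depends only on $H$, $q$, $f$ and $c$, and $\frac1M \log Z(G_{n,p}) \to \Phi$ in probability.
\end{theorem}

Thus one part of the K\L R picture survives at the threshold: a vertex partition of bounded size captures all the geometry of $K_n$ that a colouring can exploit. What remains is an optimization problem on a sparse hypergraph with independent edges. We do not obtain a closed formula for its value.

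\subsection{Further applications}

Theorem~\ref{thm:main} gives threshold versions of several other results that are usually derived from transference, including the sparse clique density theorem of~\cite{CGSS} and the counting form of the random Ramsey theorem of R\"odl and Ruci\'nski~\cite{RR}.

\begin{theorem} \label{thm:apps}
With $H$ and $p$ as in Theorem~\ref{thm:main}, each of the following, divided by $M$, converges in probability to a constant:
\begin{enumerate}
\item[(i)] for $\rho \in [0,1]$, the least number of copies of $H$ in a subgraph of $G_{n,p}$ with at least $\rho e(G_{n,p})$ edges;
\item[(ii)] the logarithm of the number of $H$-free subgraphs of $G_{n,p}$;
\item[(iii)] for $r \ge 2$, the least number of monochromatic copies of $H$ in an $r$-edge-colouring of $G_{n,p}$.
\end{enumerate}
Moreover, there is a constant $c_{H,r}>0$ such that the limit in (iii) is zero for $c<c_{H,r}$ and positive for $c>c_{H,r}$.
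\end{theorem}

\subsection{The method}

Limits in sparse random structures are usually obtained by interpolation~\cite{GT, BGT, G}. That method needs independent constraints and a convexity property, and we have neither. Instead we pass from $G_{n,p}$ to the block model by merging vertices, a small proportion at a time. There are three steps.

In Section~\ref{sec:split} we prove a limit theorem for sparse hypergraphs with independent edges that needs no convexity. Questions of this type were raised in~\cite{G, BCG}, and analogues for Gaussian spin glasses were obtained recently in~\cite{CIM, Ho}. We split a large hypergraph into many small ones, and use the symmetry between the pieces where one would normally use convexity.

The edges at one vertex of $G_{n,p}$, linked by the copies of $H$ through that vertex, resemble such a hypergraph, which we call a star. In Section~\ref{sec:stars} we show that many small stars can be exchanged for a few large ones, even though they all interact with a common environment about which nothing is assumed. In Section~\ref{sec:plant} we justify the resemblance. This uses a counting lemma for auxiliary graphs whose $2$-density is smaller than that of $H$. The idea of reducing a critical problem to supercritical auxiliary graphs also appears in~\cite{KP}.

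We work with relative entropy throughout, as do~\cite{KS, KP}. The main borrowed tools are the pinning lemma~\cite{Mo, RT, CKPZ}, Marton's coupling~\cite{Ma}, and energy and entropy increments in the style of~\cite{FK, T}.

\section{Preliminaries}

We write $\mu(\varphi)$ for the integral of $\varphi$ against $\mu$, $\D(\mu \,\|\, \nu)$ for relative entropy and $\I$ for mutual information. If the range of a random variable $X$ carries a reference probability measure $\nu$, then $\D(X \mid \F)$ denotes the expected relative entropy, with respect to $\nu$, of the law of $X$ given $\F$. Tuples carry the product reference measure. We have
\begin{equation} \label{eq:chain}
\D(X,Y \mid \F) = \D(X \mid \F) + \D(Y \mid X,\F), \qquad \D(X \mid \F,Y) = \D(X \mid \F) + \I(X;Y \mid \F).
\end{equation}
In particular, $\D$ is superadditive, and conditioning on $Y$ increases it by at most the entropy of $Y$. If $g$ is a bounded function determined by $\F$, then
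\begin{equation} \label{eq:DV}
\D(X \mid \F) \ge \EE\big[g(X) - \log \nu(e^g)\big] \ge \EE\big[g(X) - \nu(e^g) + 1\big].
\end{equation}

In Sections~\ref{sec:split} and~\ref{sec:stars} we argue along a sequence of instances and take limits along a fixed non-principal ultrafilter, so that all bounded sequences converge. An object is \emph{fixed} if it does not vary along the sequence. An $o(1)$ estimate proved for an arbitrary step of a process holds uniformly over the steps, since it applies to the worst one.

Let $\tau$ be a random function from a finite probability space $\Z$ to a fixed finite set $T$, and let $\F_0$ be a random variable. To \emph{add $\ell$ pins} to $\F_0$, choose $j \in \{0,\dots,\ell-1\}$ uniformly and sample $z_1,\dots,z_j$ from $\Z$, independently of everything else, and form $\F = (\F_0, j, z_1, \tau(z_1), \dots, z_j, \tau(z_j))$. Conditioning on the pins increases a relative entropy by at most $\ell \log|T|$. We need the following form of the pinning lemma.

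\begin{lemma} \label{lem:pin}
If $\ell \to \infty$ and $Y$ is any random variable with $\I(\tau;Y \mid \F) = o(\ell)$, then
\[
\EE\, \EE_{z \in \Z} \big\| \Pr(\tau(z) = \cdot \mid \F,Y) - \Pr(\tau(z) = \cdot \mid \F) \big\|_1 = o(1).
\]
\end{lemma}

\begin{proof}
Choose a positive integer $\ell' = o(\ell)$ with $\I(\tau;Y \mid \F) = o(\ell')$, and let $P_i$ consist of $i$ further independent points together with their values under $\tau$. By the chain rule,
\[
\sum_{i<\ell'} \I(\tau(z);Y \mid \F,P_i,z) \le \I(\tau;Y \mid \F),
\]
so some term is $o(1)$. For this $i$, we have $\I(\tau(z);Y \mid \F,z) \le \I(\tau(z);P_i \mid \F,z) + o(1)$. Let $h_j$ be the entropy of $\tau(z)$ given $z$, $\F_0$ and exactly $j$ pinned values. Then $\I(\tau(z);P_i \mid \F,z) = \frac1\ell \sum_{j<\ell} (h_j - h_{j+i}) \le \frac{\ell'}{\ell} \log|T|$. Now apply Pinsker's inequality.
\end{proof}

\section{Sparse hypergraphs via splitting} \label{sec:split}

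Fix integers $k \ge 2$ and $\lambda \ge 1$. A \emph{marked hypergraph} $X$ of size $d$ over finite alphabets $(U,A)$ consists of \emph{labels} $u_1,\dots,u_d \in U$ on the vertex set $[d]$ and a list of $\lambda d$ \emph{bonds} $(e,a)$, each with a tuple $e \in [d]^k$ and a \emph{mark} $a \in A$. We write $u_e \in U^k$ for the labels on $e$. The statistic $s(X)$ lists the number of vertices with each label and the number of bonds with each value of $(u_e,a)$, all divided by $d$.

A \emph{channel} $K$ from $(U,A)$ to $(U',A')$ turns $X$ into a random marked hypergraph $KX$ with the same tuples. It independently replaces each label $u_i$ by $u_i' \sim K(\cdot \mid u_i)$, and then each mark $a$ by $a' \sim K(\cdot \mid u'_e,a)$. In this section the reference measure on marked hypergraphs is uniform.

\begin{proposition} \label{prop:split}
Fix the alphabets, a smooth function $f$ and finitely many channels $K$ with weights $c_K \ge 0$. Then
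\[
\max_X \Big( \EE f(s(X)) - \frac1d \sum_K c_K \D(KX) \Big),
\]
where $X$ ranges over random marked hypergraphs of size $d$, converges as $d \to \infty$.
\end{proposition}

The maximum is bounded, as one sees by taking $X$ uniform. Choose sequences $d' \to \infty$ and $d$, with $d/d' \to \infty$, along which it tends to its lower and upper limits respectively. Let $X$ be optimal of size $d$. Add the identity channel to the list, with weight zero, and fix a small $\e>0$. It suffices to construct $X'$ of size $d'$ with
\begin{equation} \label{eq:goal}
\EE f(s(X')) = \EE f(s(X)) + O(\sqrt\e) \quad \text{and} \quad \frac{\D(KX')}{d'} \le \frac{\D(KX)}{d} + O(\sqrt\e) \ \text{ for every } K,
\end{equation}
where the implied constants do not depend on $\e$. Put $R = 1/\e$, and choose $Q$, then $\gamma$, then an integer $h$, so that
\[
(R+2)/\log Q \le \e^2, \qquad \sqrt\gamma \log Q \le \e, \qquad h \ge Q^2/\e.
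\]

\subsection{States and stability}

Let $L = \lfloor d/(d'+d'^{2/3}) \rfloor$ and let $\chi \colon [d] \to [L]$ be uniformly random and independent of $X$. Its fibres are the \emph{classes}. We shall gradually replace the bonds of $X$ by bonds inside classes.

A \emph{candidate} is produced from an infinite sequence of independent uniform vertices. Its tuple consists of the first term and the next $k-1$ terms that lie in the same class. Its \emph{outcome} is either a mark, in which case it is \emph{accepted}, or a rejection. Under the reference measure, an outcome is a uniform mark with probability $1/h$ and a rejection otherwise. We shall use at most $h\lambda d$ candidates, so the number containing a given vertex has bounded second moment. By the Cauchy--Schwarz inequality, any random vertex set of expected size $o(d)$ therefore meets $o(d)$ candidates in expectation.

A \emph{state} consists of the labels of $X$, a list of \emph{old} bonds taken from $X$, a list of candidates with outcomes, and the \emph{public data}, namely $\chi$ and the sequences defining the candidates. Its statistic $s$ counts old bonds and accepted candidates together. Its \emph{$K$-view} is obtained by passing the labels and marks through $K$, and $\D_K$ denotes the relative entropy of the $K$-view given the public data. Initially there are no candidates and $\D_K = \D(KX)$.

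Let $\omega$ denote all the randomness in use apart from $\chi$. Whenever we sample from a distribution on a finite set, we add an independent uniform variable to $\omega$ and compare it with the cumulative probabilities. Thus $\omega$ is independent of $\chi$, and everything is a function of $(\omega,\chi)$. A \emph{perturbation} is a map $\tilde\chi$, jointly distributed with $(\omega,\chi)$, such that $(\omega,\tilde\chi)$ has the same law as $(\omega,\chi)$,
\[
\EE |\{i \colon \chi(i) \ne \tilde\chi(i)\}| = o(d) \quad \text{and} \quad \I(\omega;\chi,\tilde\chi) = o(d).
\]
A string $Y(\omega,\chi)$ of length $O(d)$ over a fixed alphabet is \emph{stable} if it is unchanged when the classes are renamed and, for every perturbation, it differs from $Y(\omega,\tilde\chi)$ in $o(d)$ places in expectation. Enlarging $\omega$ preserves stability. A \emph{labelling} is a string indexed by $[d]$. The next lemma says that a stable labelling cannot tell the classes apart.

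\begin{lemma} \label{lem:homog}
Let $\tau$ be a stable labelling and let $T$ be the set of vertices where it takes a given value. Then
\[
\EE \sum_{l \in [L]} \Big| |T \cap \chi^{-1}(l)| - |T| |\chi^{-1}(l)|/d \Big| = o(d).
\]
\end{lemma}

\begin{proof}
Write the sum as $\sum_l \zeta_l y_l(\omega,\chi)$, where $y_l$ is the quantity inside the absolute value and $\zeta_l = \pm 1$ is its sign. Note that $\I(\chi;\omega,\zeta) \le L \log 2 = o(d)$. For $i = 1,\dots,d$ in turn, condition on $\omega$, $\zeta$ and $\chi(1),\dots,\chi(i-1)$, and couple $\chi(i)$ maximally with a uniform element $\tilde\chi(i)$ of $[L]$. Then $\tilde\chi$ is uniform and independent of $(\omega,\zeta)$. If $\eta_i$ is the conditional probability that $\chi(i) \ne \tilde\chi(i)$, then $\eta = \frac1d \sum_i \EE \eta_i = o(1)$, by the chain rule and Pinsker's inequality.

When $\chi(i) \ne \tilde\chi(i)$, the conditional law of $\tilde\chi(i)$ is at most $1/\eta_i$ times the uniform law. Compare the law of $\tilde\chi$ given $(\omega,\chi)$ with the law obtained by resampling each value of $\chi$ with probability $\eta$, which does not involve $\omega$. This gives
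\[
\I(\omega;\chi,\tilde\chi) = \I(\omega;\tilde\chi \mid \chi) \le d \log\frac{1}{1-\eta} + \sum_i \EE\Big[\eta_i \log \frac{1}{\eta_i\eta}\Big] = o(d).
\]
So $\tilde\chi$ is a perturbation, and by stability $\EE\sum_l \zeta_l y_l(\omega,\chi) = \EE\sum_l \zeta_l y_l(\omega,\tilde\chi) + o(d)$. Given $(\omega,\zeta)$, the variables $y_l(\omega,\tilde\chi)$ have equal expectations, by symmetry, and they sum to zero. Hence the last expectation vanishes.
\end{proof}

To \emph{round} a family of real numbers, we add a common independent uniform element of $[0,\eta]$ and round down to multiples of $\eta$, where $\eta>0$ is fixed and as small as we wish.

\begin{lemma} \label{lem:closure}
Suppose that the outcomes in a state are stable and that $\tau$ is a stable labelling.
\begin{enumerate}
\item[(a)] If further candidates are added, with outcomes drawn from distributions determined by $\tau_e$, then the outcomes remain stable.
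\item[(b)] Let $\F$ be the $K$-view together with $\Theta(d)$ pins on $\tau$. The labelling that assigns to $i$ the roundings of $\Pr(\tau_i = \cdot \mid \F)$ and of $s$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
Invariance under renaming is clear. Take a perturbation, and use a tilde for objects computed from $(\omega,\tilde\chi)$. The two tuples of a candidate agree unless one of them contains a vertex at which $\chi \ne \tilde\chi$. So only $o(d)$ tuples change, and only $o(d)$ meet the set where $\tau \ne \tilde\tau$. This proves (a), and shows that $\EE\|s - \tilde s\| = o(1)$.

For (b), observe that $\tilde\F$ is determined by $\F$, $\tilde\chi$ and the changes in the viewed outcomes and pinned values. There are $o(d)$ such changes in expectation, so they have entropy $o(d)$. Since $\F$ contains $\chi$,
\[
\I(\tau;\tilde\F \mid \F) \le \I(\omega;\tilde\chi \mid \chi) + o(d) = o(d).
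\]
By Lemma~\ref{lem:pin}, the law of $\tau_i$ given $\F$ is on average within $o(1)$ of its law given $(\F,\tilde\F)$. The definition of a perturbation is symmetric, so the same holds for $\tilde\tau_i$ and $\tilde\F$. As $\tau$ is stable, $\Pr(\tau_i = \cdot \mid \F)$ and $\Pr(\tilde\tau_i = \cdot \mid \tilde\F)$ are on average within $o(1)$ of each other. Finally, the shift used in rounding is independent of the unperturbed numbers, so each of these lies within $o(1)$ of a rounding boundary with probability $o(1)$.
\end{proof}

\subsection{One stage of the replacement}

Suppose that the outcomes so far are stable and that at least $\e d$ old bonds remain. Shuffle the old bonds uniformly; by convexity, this increases no $\D_K$. Put $J = \lceil R/\gamma \rceil$ and $r_i = \lceil \e^{i+1} d \rceil$ for $0 \le i \le J$. Let $\G_i$ be the state with its last $r_i$ old bonds removed.

A stable labelling $\tau$ is \emph{available at level $i$} if it is computed from $\G_i$ and fresh randomness. For such a $\tau$, let $\mu^\tau$ be the law of $(\tau_e,a)$ when $(e,a)$ is the last old bond. Because of the shuffle, any old bond not used in computing $\tau$ gives the same law. Let $\nu^\tau$ be the corresponding law when $(e,a)$ is uniform and independent of $\tau$. Define
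\[
E(\tau) = \lim \D(\mu^\tau \,\|\, \nu^\tau), \qquad E_i = \sup\{E(\tau) \colon \tau \text{ is available at level } i\},
\]
so that $0 \le E_0 \le \dots \le E_J$.

\medskip
\noindent {\bf Case 1. $E_J > R$.} We delete the last $r_J$ old bonds. No $\D_K$ increases. By~\eqref{eq:chain} and the data processing inequality, the value of $\D_K$ for the identity channel falls by at least $Rr_J$.

\medskip
\noindent {\bf Case 2. $E_J \le R$.} Choose $i<J$ with $E_{i+1} \le E_i + \gamma$. Choose $\tau$, available at level $i$ and determining the labels $u$, with $E(\tau) \ge E_i - \gamma$. Put $\kappa_0 = d\mu^\tau/d\nu^\tau$ and $\kappa = \min(\kappa_0,Q)$. We delete the last $r_{i+1}$ old bonds and then perform $r_i - r_{i+1}$ \emph{steps}. In a step we delete the last remaining old bond and add $h$ candidates, each of which receives the mark $a$ with probability $\kappa(\tau_e,a)/(h|A|)$. The outcomes remain stable, by Lemma~\ref{lem:closure}(a).

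\begin{claim} \label{cl:stage}
In total, these steps increase each $\D_K$ by at most $O(\e r_i)$. For any smooth $f$, they change $\EE f(s)$ by $O(\e r_i/d)$.
\end{claim}

\begin{proof}
Fix $K$. Add $\Theta(d)$ pins on $\tau$, few enough that conditioning on them changes $\D_K$ by at most $\e r_i$. We shall show that, conditioned on the pins, $\D_K$ increases by at most $O(\e)$ in each step.

Let $\F$ consist of the pins and the $K$-view just after the old bond has been deleted. Let $u'$ be the labels in this view and let $m_v$ be the rounding of $\Pr(\tau_v = \cdot \mid \F)$. Let $\rho$ be the labelling that records $\tau$, $u'$, $m$ and the rounding of the current statistic. By Lemma~\ref{lem:closure}(b), $\rho$ is available at level $i+1$, and it does not use the bond just deleted. Since $\rho$ determines $\tau$,
\[
\D(\mu^\rho \,\|\, \kappa_0\nu^\rho) = \D(\mu^\rho \,\|\, \nu^\rho) - \D(\mu^\tau \,\|\, \nu^\tau) \le 2\gamma + o(1).
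\]
Also, $(\kappa_0 - \kappa)\nu^\rho$ is a positive measure of mass at most $\mu^\tau(\kappa_0>Q) \le (R+2)/\log Q \le \e^2$. By Pinsker's inequality, every function $\varphi$ with $-B_1 \le \varphi \le B_2$, where $B_1,B_2 \ge 0$, satisfies
\begin{equation} \label{eq:close}
\nu^\rho(\kappa\varphi) - \mu^\rho(\varphi) \le \e^2 B_1 + O\big(\sqrt\gamma(B_1+B_2)\big).
\end{equation}

We now estimate the cost of one of the $h$ candidates. Put
\[
\kappa'(\tau_e,u'_e,a') = \frac{|A'|}{|A|} \sum_{a} \kappa(\tau_e,a) K(a' \mid u'_e,a).
\]
Let $\hat\kappa(a')$ be its expectation given $\F$, the earlier candidates of this step as seen through $K$, and the sequence defining $e$. The viewed outcome is $a'$ with conditional probability $\hat\kappa(a')/(h|A'|)$. So, with $a'$ uniform in $A'$, the candidate adds at most
\begin{equation} \label{eq:cost}
\tfrac1h \EE\big[\hat\kappa \log\hat\kappa - \hat\kappa + 1\big] + O(Q^2/h^2)
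\end{equation}
to the relative entropy.

Under this conditioning, the law of $\tau_e$ is on average within $o(1)$ of the product of the laws $\Pr(\tau_{e_j} = \cdot \mid \F)$. To see this, sample the first $j-1$ coordinates of a tuple in every class at once, and let $Y$ consist of these vertices, their values under $\tau$ and the earlier candidates of the step. Then $\I(\tau;Y \mid \F) = O(L) = o(d)$. The $j$th coordinate of the candidate may be taken to be a uniform vertex independent of $Y$, which selects the class, so Lemma~\ref{lem:pin} applies for each $j$.

Now define
\[
g(u'_e,m_e,a') = \log\max\Big(\e,\ \sum_{b_1,\dots,b_k} \kappa'(b,u'_e,a') \prod_{j} m_{e_j}(b_j)\Big),
\]
and let $\bar g(\rho_e,a)$ be the mean of $g$ when $a' \sim K(\cdot \mid u'_e,a)$. Both functions lie between $\log\e$ and $\log Q + O(1)$. If the rounding is fine enough, then with probability $1-o(1)$ we have $\hat\kappa\log\hat\kappa - \hat\kappa \le \hat\kappa g - e^g + 2\e$. The rounding shift is independent of everything else, so we may regard it as part of $\F$, and then $\EE[\hat\kappa g] = \EE[\kappa' g]$. By Lemma~\ref{lem:homog}, the law of $\rho_e$ changes by $o(1)$ if $e$ is replaced by a uniform element of $[d]^k$. Thus, by~\eqref{eq:cost}, the $h$ candidates together add at most
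\[
\nu^\rho(\kappa\bar g) - \EE e^g + 1 + O(\e),
\]
where $(e,a')$ is uniform in the second term. On the other hand, by~\eqref{eq:chain} and~\eqref{eq:DV}, deleting the old bond removed at least $\mu^\rho(\bar g) - \EE e^g + 1$. By~\eqref{eq:close}, the net increase is at most $O(\e)$.

Finally, let $\varphi(\rho_e,a)$ be the partial derivative of $f$ in the coordinate $(u_e,a)$, evaluated at the rounded statistic. By Taylor's theorem and Lemma~\ref{lem:homog}, the step changes $\EE f(s)$ by $(\nu^\rho(\kappa\varphi) - \mu^\rho(\varphi) + O(\e))/d$. Apply~\eqref{eq:close} to $\varphi$ and $-\varphi$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
After a bounded number of stages, fewer than $\e d$ old bonds remain, and we delete them. We may assume that $\D(X) = O(d)$. Indeed, if some $c_K$ is positive, this follows from optimality, since $KX$ contains all the tuples; if none is, the proposition is a statement about $\max_X f(s(X))$, and the statistic of any $X$ can be approximated by a random $X$ with $\D(X) \le Bd$ at a loss that vanishes as $B \to \infty$.

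For the identity channel, $\D_K$ therefore starts at $O(d)$. It is always non-negative and it increases by at most $O(\e d)$ in total. Hence only $O(\e d)$ bonds are deleted in Case~1. Only $O(\e d)$ are deleted without replacement in Case~2, and so the final state satisfies
\[
\D_K \le \D(KX) + O(\e d) \quad \text{and} \quad \EE f(s) = \EE f(s(X)) + O(\e).
\]
Let $xd$ be the number of accepted candidates. Applying the second estimate to the smooth function $\sqrt{1+(x-\lambda)^2}$ gives $\EE|x-\lambda| = O(\sqrt\e)$.

Choose a class uniformly at random. With probability $1-o(1)$, its size is at least $d'$ and at most $(1+o(1))d'$. Its statistic is within $o(1)$ of $s$ in expectation. This follows from Lemma~\ref{lem:homog}, applied to the stable labelling that records $u_v$ and the number of accepted candidates of each kind that start at $v$, truncated at an arbitrarily large constant. To form $X'$, keep the first $d'$ vertices of the class and the first $\lambda d'$ accepted candidates inside them, and make up any shortfall with uniformly random bonds. If the class is too small, let $X'$ be uniform. In expectation, $O(\sqrt\e d')$ bonds are discarded or added, which gives the first part of~\eqref{eq:goal}.

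For the second part, condition on $\chi$ and on the class of each candidate. The reference measure is then a product over the classes, so by~\eqref{eq:chain} the viewed labels, tuples and outcomes in our class have relative entropy at most $\D_K/L$ on average. If they had the reference law, and the added bonds had uniform viewed marks, then $KX'$ would be uniform. Each added bond contributes at most $\log|A'|$. Data processing and convexity now give $\D(KX') \le \D_K/L + O(\sqrt\e d')$, and $Ld' = (1-o(1))d$.
\end{proof}

We shall use the proposition in the following form. A \emph{profile} $w$ consists of a distribution on $U$ and, for each element of $U^k$, a distribution on $A$. We identify it with the resulting law of $(u_1,\dots,u_k,a)$, where the $u_i$ are independent, and call it \emph{positive} if this law has full support. Let $\nu_w$ be the law of the marked hypergraph with uniform tuples whose labels and marks are drawn independently according to $w$. A channel is \emph{refining} if each output label determines the input label. In that case $K\nu_w = \nu_{Kw}$ for a profile $Kw$. Given $\sigma \in [q]^d$, let $(X,\sigma)$ denote $X$ with the labels $(u_i,\sigma_i)$. For a smooth $f$, put
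\begin{equation} \label{eq:F}
F(X) = \log \sum_{\sigma \in [q]^d} \exp\big(d f(s(X,\sigma))\big).
\end{equation}

\begin{corollary} \label{cor:split}
Fix $F$, a positive profile $w$ and finitely many refining channels $K$, with $Kw$ positive, and weights $c_K \ge 0$. Then the following converges as $d \to \infty$:
\begin{equation} \label{eq:Theta}
\Theta_d = \frac1d \max_\mu \Big( \mu(F) - \D(\mu \,\|\, \nu_w) - \sum_K c_K \D(K\mu \,\|\, K\nu_w) \Big).
\end{equation}
\end{corollary}

\begin{proof}
Let $X \sim \mu$. By the Gibbs variational principle, $\mu(F) - \D(X)$ is the maximum of $d\,\EE f(s(X,\sigma)) + d\log q - \D(X,\sigma)$ over all $\sigma$ jointly distributed with $X$. Changing the reference measures from $\nu_w$ and $K\nu_w$ to uniform ones adds $d$ times a fixed linear function of $\EE s(X)$, with an error proportional to the expected number of tuples that have a repeated vertex. Only laws with $\D(X) = O(d)$ are relevant, and for these that number is $o(d)$, by~\eqref{eq:DV}. So Proposition~\ref{prop:split} applies to $(X,\sigma)$.
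\end{proof}

\section{Merging stars via regularity} \label{sec:stars}

Let $\X$ and $\Y$ be finite probability spaces and put $\Z = \X^k \times \Y$. A \emph{star} $S$ of size $d$ consists of \emph{positions} $x_1,\dots,x_d \in \X$ and a list of $\lambda d$ pairs $(e,y) \in [d]^k \times \Y$. Under the reference measure, these are all independent and the tuples are uniform. We write $\EE_S$ for expectation over a star with this law, everything else being held fixed.

In this section, a \emph{labelling} $\tau$ is a pair of maps $\tau^0 \colon \X \to U$ and $\tau^1 \colon \Z \to A$. It turns $S$ into a marked hypergraph $S^\tau$ with labels $\tau^0(x_i)$ and marks $\tau^1(x_e,y)$. Its profile is the law of $(\tau^0(x_1),\dots,\tau^0(x_k),\tau^1(x,y))$ for $(x,y)$ drawn from $\Z$. Given a probability measure $\varrho$ on labellings, which we think of as the environment, and a list $\bS$ of stars, put
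\[
Z(\bS) = \sum_\alpha \varrho(\alpha) \exp\Big( \sum_{S \in \bS} F(S^\alpha) \Big).
\]

\begin{proposition} \label{prop:stars}
Fix $k$, $\lambda$, the alphabets and a function $F$ as in~\eqref{eq:F}. For every $\e>0$ there is $\eta>0$ such that the following holds for all $\X$, $\Y$ and $\varrho$. Suppose that $1/\eta \le d_1,d_2 \le \eta N$ and $|\X| \le \eta N$, and let $\bS_i$ consist of $\lfloor N/d_i \rfloor$ independent random stars of size $d_i$. Then
\[
|\EE\log Z(\bS_1) - \EE\log Z(\bS_2)| \le \e N.
\]
\end{proposition}

\subsection{A counting lemma for stars}

The \emph{distance} between two marked hypergraphs of size $d$ is the number of vertices whose labels differ plus the number of places in the list of bonds where $(e,u_e,a)$ differs. It is at most $(1+\lambda)d$. Lipschitz conditions refer to this distance. Note that $F$ is $O(1)$-Lipschitz and $|F| = O(d)$. Given a channel $K$ and a function $g$ of its output, we write $\bar g(X)$ for the mean of $g(KX)$ with $X$ fixed. If $g$ is $L$-Lipschitz, then so is $\bar g$, as one sees by using the same channel noise for two inputs.

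\begin{lemma} \label{lem:count}
Given $L,\e>0$, there are $\eta,\theta \in (0,1)$, and given also $|A|$ there is an integer $B$, such that the following hold for large $d$. None of $\eta$, $\theta$ and $B$ depends on $|U|$.
\begin{enumerate}
\item[(a)] If the profiles $w$ and $w'$ are within $\eta$ in total variation, then $|\log\nu_w(e^\varphi) - \log\nu_{w'}(e^\varphi)| \le \e d$ for all $L$-Lipschitz $\varphi$.
\item[(b)] In any labelling, one can split each fibre of $\tau^0$ into at most $B$ parts so that the resulting labelling $\tau$ and its profile $w$ satisfy $|\log\EE_S e^{\varphi(S^\tau)} - \log\nu_w(e^\varphi)| \le \e d$ for all $L$-Lipschitz $\varphi$.
\item[(c)] If $X \sim \nu_w$, $K$ is a channel and $\varphi$ and $g$ are $L$-Lipschitz, then
\[
\log\EE\exp\big(\varphi(X) \pm \theta(g(KX) - \bar g(X))\big) \le \log\nu_w(e^\varphi) + \theta\e d.
\]
\end{enumerate}
\end{lemma}

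\begin{proof}
Let $\e'$ be small compared with $\e/L$. Call a bond \emph{bad} if it repeats a vertex, shares two vertices with another bond or contains a vertex of degree greater than $\Delta$, and \emph{good} otherwise. For any constant $C_0$, we can choose $\Delta$ so that the probability of having more than $\e' d$ bad bonds is at most $e^{-C_0d}$. Indeed, there are at most $k\lambda d/\Delta$ vertices of large degree, a bond meets a given set of this size with probability $O(1/\Delta)$, and there are at most $2^d$ such sets. Moreover, each bond repeats a vertex or shares two with an earlier bond with conditional probability $O(1/d)$, and if it has no vertex of large degree then it meets at most $k\Delta$ others. All the exponents in the lemma oscillate by $O(Ld)$, so events of probability $e^{-C_0d}$ can be ignored when $C_0$ is large. We may therefore fix the tuples and assume that at most $\e' d$ bonds are bad.

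For (a), couple the labels, and then the marks, optimally. Each vertex and each good bond contributes to the distance with probability $O(\eta)$. These events are independent for distinct vertices and for disjoint bonds, and the good bonds split into $k\Delta$ matchings. If $\eta$ is small, the distance therefore exceeds $2\e' d$ with probability at most $e^{-C_0d}$.

For (c), condition on $X$. Freezing the channel noise at the vertices of large degree changes $g(KX)$ by $O(L\e' d)$. Each remaining noise variable affects it by at most $L(1+\Delta)$. By Azuma's inequality, the conditional logarithmic moment generating function of $g(KX) - \bar g(X)$ at $\pm\theta$ is $O(\theta L\e' d + \theta^2L^2\Delta^2 d)$. This suffices if $\theta$ is small.

For (b), let $W_a(x_1,\dots,x_k) = \Pr_y(\tau^1(x,y) = a)$, and let $W_a^{(i)}$ be obtained from it by averaging $x_i$ over its fibre. Let $\xi>0$ be small. Given $\phi \colon \X \to [0,1]$, consider the covariance of $\phi(x_i)$ and $W_a$ as $x_i$ ranges over a fibre and the other coordinates stay fixed. Suppose that its mean absolute value exceeds $\xi$ for some $\phi$, $i$ and $a$. By convexity we may take $\phi$ to be $\{0,1\}$-valued, and then splitting the fibres according to $\phi$ increases $\|W_a^{(i)}\|_2^2$ by at least $\xi^2$. After at most $k|A|/\xi^2$ such refinements, no such $\phi$ exists.

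Now consider at most $\Delta$ bonds that share one vertex $v$ and are otherwise disjoint. Condition on the label of $v$ and on the positions of the other vertices. Then the marks of these bonds are within $\xi' = \Delta|A|^\Delta\xi$ of being independent, on average. This follows by splitting off one bond at a time, with $\phi$ the product of the functions $W_a$ for the bonds that remain.

Reset the marks of the bad bonds to a default value, which changes $\varphi$ by at most $L\e' d$. Go through the vertices $v$ in turn, and give each good bond at $v$ its own independent position for $v$, drawn from the fibre containing $x_v$. This leads from the law of $S^\tau$ to $\nu_w$. In the step at $v$, let $\varphi^*$ be the value of $\varphi$ after resetting the labels of $v$ and of its neighbours along good bonds, and the marks of all bonds that meet these vertices. Then $|\varphi - \varphi^*| \le C_1$ for a constant $C_1 = C_1(k,L,\Delta)$, and $\varphi^*$ is independent of all the positions used for these vertices. By the previous paragraph, the step changes $\EE e^\varphi$ by at most $2\xi' e^{C_1}\EE e^{\varphi^*} \le 2\xi' e^{2C_1}\EE e^\varphi$. Taking $\xi$ small and multiplying over the $d$ steps proves (b).
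\end{proof}

\subsection{Lipschitz densities}

Fix $C \ge 1$, and fix $R \ge 1$ with $|F| \le Rd/4$. Let $w$ be a positive profile and let $\pi$ be a distribution on finitely many refining channels $K$ with $Kw$ positive. Write $\Theta_d(w,\pi)$ for~\eqref{eq:Theta} with $c_K = C\pi(K)$. For a function $\psi$ and $X \sim \nu_w$, define
\[
g_K(KX) = \log\EE\big[e^{\psi(X)} \mid KX\big] \quad \text{and} \quad P_\psi = F - \psi - C\sum_K \pi(K)\bar g_K.
\]
Given $KX$, the labels of $X$ are known and its marks are independent, with laws $K^*(\cdot \mid u'_e,a')$ that depend only on the corresponding output. Hence $g_K$ is $L$-Lipschitz whenever $\psi$ is. If $\nu_w(e^\psi) = 1$, then $(K\nu_w)(e^{g_K}) = 1$, and the expression being maximized in~\eqref{eq:Theta} equals $\mu'(P_\psi)$ at $\mu' = e^\psi\nu_w$.

\begin{lemma} \label{lem:dual}
For every $\e>0$ there is $L_1$, depending only on $\e$, $C$, $R$ and the Lipschitz constant of $F$, such that the following hold for all $w$ and $\pi$ and all large $d$.
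\begin{enumerate}
\item[(i)] If $\mu(\varphi) - \log\nu_w(e^\varphi) \le 2Rd$ for all $L_1$-Lipschitz $\varphi$, then there is an $L_1$-Lipschitz $\psi$ with $\nu_w(e^\psi) = 1$ and $\mu(P_\psi) \le (\Theta_d(w,\pi)+\e)d$.
\item[(ii)] There is an $L_1$-Lipschitz $\psi$ with $\nu_w(e^\psi) = 1$ and $P_\psi \ge (\Theta_d(w,\pi)-\e)d$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be $L_0$-Lipschitz, where $L_0 \ge 1$. Put $\e' = \e/(2C+4)$, $L' = L_0e^{3R/\e'}$ and $L_1 = (C+3)L'$. For $\mu$ as in (i), let $j(L)$ be the maximum of $\mu(\varphi) - \log\nu_w(e^\varphi)$ over $L$-Lipschitz $\varphi$. On $[L_0,L']$ this function is non-decreasing and takes values in $[0,2Rd]$, so there is a point $L$ at which it is differentiable and $Lj'(L) \le \e' d$. Let $\psi$ be a maximizer for this $L$, normalized so that $\mu' = e^\psi\nu_w$ is a probability measure. If $\varphi$ is $L$-Lipschitz, then $\psi + x\varphi$ is $(1+|x|)L$-Lipschitz, and differentiating at $x=0$ gives
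\begin{equation} \label{eq:smooth}
|\mu(\varphi) - \mu'(\varphi)| \le Lj'(L) \le \e' d.
\end{equation}
Hence $|\mu(P_\psi) - \mu'(P_\psi)| \le \e d/2$. Since $\mu'(P_\psi) \le d\Theta_d$, this proves (i).

For (ii), let $\mu$ be optimal in~\eqref{eq:Theta}. Comparison with $\nu_w$ shows that $\D(\mu \,\|\, \nu_w) \le Rd$, so we may construct $\psi$ and $\mu'$ as above. By~\eqref{eq:DV}, $\mu(P_\psi) \ge d\Theta_d$, and so $x = \mu'(P_\psi) \ge (\Theta_d - \e/2)d$. Replace $\psi$ by $\psi' = \psi - \max(x - P_\psi,0)$, which is $L_1$-Lipschitz. This increases no $g_K$, so $P_{\psi'} \ge x$ everywhere. Since $|P_\psi| = O(d)$, we have $\mu'(P_\psi \ge x-1) = \Omega(1/d)$, and thus $\nu_w(e^{\psi'}) = \Omega(1/d)$. Normalizing $\psi'$ therefore lowers $P_{\psi'}$ by only $O(\log d)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stars}}

Consider a sequence of instances in which $d_1,d_2 \to \infty$ and $d_1,d_2,|\X| = o(N)$. For a list of independent random stars of total size $O(N)$, put $\Psi = (1+C)\log\EE Z(\bS)^{1/(1+C)}$. Exposing first the positions and then the bonds gives a martingale with bounded differences, so $\Psi = \EE\log Z(\bS) + O(N/C)$ by Azuma's inequality.

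Call stars of size $d_1$ \emph{old} and stars of size $d_2$ \emph{new}. By symmetry, it is enough to show, for fixed $C$ and small $\e>0$, that replacing the old stars by new ones lowers $\Psi$ by at most $O(\e N)$. From now on, implied constants may depend on $C$ but not on $\e$.

By the Gibbs variational principle, $\Psi$ is the maximum, over all joint laws of $\alpha$ and $\bS$, of
\begin{equation} \label{eq:V}
\EE\sum_{S \in \bS} F(S^\alpha) - \D(\alpha,\bS) - C\,\D(\bS),
\end{equation}
where the reference measure for $\alpha$ is $\varrho$. The optimal law has density proportional to $\exp(\sum_S F(S^\alpha))Z(\bS)^{-C/(1+C)}$. Under this law the old stars are exchangeable, and each has conditional density at most $e^{Rd_1}$ given everything else.

Take $L_1$ from Lemma~\ref{lem:dual} and put $L_2 = L_1/\e$. Take $\theta$ from Lemma~\ref{lem:count} with parameters $(L_2,\e)$ and put $\gamma = \theta\e$. Take $\eta$ from Lemma~\ref{lem:count} with parameters $(3L_2,\gamma)$, and let $\eta'$ be sufficiently small compared with $\eta$. We work in stages. Each stage starts from the optimal law for the current list, in which the old stars have total size at least $\e N$.

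\subsubsection{Choosing a labelling}

Let $r_i = \lceil \e^{i+1}N/d_1 \rceil$, and let $\G_i$ consist of $\alpha$ and all the stars except the last $r_i$ old ones. Suppose that a labelling $\tau$ over fixed alphabets and an $L_2$-Lipschitz function $\varphi$ are computed from $\G_i$. With $S_*$ the last old star, put
\[
E(\tau,\varphi) = \lim \frac{1}{d_1}\EE\big[\varphi(S_*^\tau) - \log\EE_S e^{\varphi(S^\tau)}\big],
\]
and let $E_i$ be the supremum over all such pairs. Allowing independent randomness in the computation does not change $E_i$, since it can be fixed at its best value. By exchangeability, $S_*$ can be replaced by any old star that the computation does not use. By~\eqref{eq:DV}, $0 \le E_0 \le E_1 \le \dots \le R$.

Choose $i \le R/\gamma$ with $E_{i+1} \le E_i + \gamma$, and choose $(\tau,\varphi_0)$, computed from $\G_i$, with $E(\tau,\varphi_0) \ge E_i - \gamma$. We may refine $\tau$ without changing this value. In particular, we assume that it determines the labels and marks given by $\alpha$, so that $F(S^\alpha)$ is a function of $S^\tau$. Let $A$ now denote the mark alphabet of $\tau$, and let $\M$ be a finite $\eta'$-net of distributions on $A$. Take $B$ from Lemma~\ref{lem:count} with parameters $(3L_2,\gamma)$ and mark alphabet $A \times A \times \M$.

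Refine $\tau^0$ until no further splitting of each fibre into at most $B$ parts changes the conditional law of the mark given the $k$ labels by more than $\eta'$ on average. By the usual energy increment, a bounded number of refinements is enough. Then approximate the profile of $\tau$ to within $\eta'$ by a positive profile $w$ from a fixed finite list.

Now let $m \colon \Z \to \M$ be any map, and let $u$ be the refinement of $\tau^0$ given by Lemma~\ref{lem:count}(b) for the marks $(\tau^1,m)$. The law of $u$ given $\tau^0$, and the law of $m$ given $\tau^1$ and the $k$ labels under $u$, define a refining channel. Approximate it to within $\eta'$ by a refining channel $K$ from a fixed finite list, with $Kw$ positive. By our choice of $\tau^0$, the profile of $(u;\tau^1,m)$ is within $O(\eta')$ of the profile of the pair $(X,KX)$, where $X \sim \nu_w$. Here we regard the pair as a single marked hypergraph with two marks on each bond. Parts (a) and (b) of Lemma~\ref{lem:count} give
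\begin{equation} \label{eq:model}
\log\EE_S \exp\varphi(S^\tau,S^{u,m}) = \log\EE\exp\varphi(X,KX) \pm 2\gamma d
\end{equation}
for all $3L_2$-Lipschitz $\varphi$, for $d \in \{d_1,d_2\}$ and for every outcome of $\tau$ and $m$.

\subsubsection{The steps of a stage}

Choose $b = o(N)$ with $d_1,d_2,|\X| = o(b)$. A \emph{group} consists of $\lfloor b/d_1 \rfloor$ old stars or of $\lfloor b/d_2 \rfloor$ new ones. Delete the last $r_{i+1}$ old stars, which lowers~\eqref{eq:V} by at most $O(\e r_id_1)$. Divide the other old stars outside $\G_i$ into groups, deleting any that are left over. The first group will stay in place, and we write $\G^*$ for $\G_i$ together with this group. Going through the other groups from last to first, we delete each and add a new group, drawn with fresh randomness from a law determined by $\G^*$.

Add $\Theta(N)$ pins on $\tau^1$, few enough that conditioning on them changes $\D(\bS)$ by at most $\e r_id_1$. We shall show that, with $\D(\bS)$ conditioned on the pins, each step lowers~\eqref{eq:V} by at most $O(\e b)$.

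Fix a step, and let $\F$ consist of the pins and the stars present after the deletion. Let $m(z) \in \M$ approximate $\Pr(\tau^1(z) = \cdot \mid \F)$, and take $u$ and $K$ as above. Let $\pi$ be an approximation, from a sufficiently fine fixed finite list, to the law of $K$ given $\G^*$. None of these objects uses the deleted group. Put $\F^+ = (\F,u,w,K,\pi)$. The additional data have entropy $o(b)$, so by~\eqref{eq:chain} we may condition on $\F^+$ in place of $\F$ at a cost of $o(b)$.

\subsubsection{Deleting the old group}

Given $(w,\pi)$, the marked hypergraphs $S^\tau$ of the deleted stars have a common law $\mu$. The bound on conditional densities and~\eqref{eq:model} show that $\mu$ satisfies the hypothesis of Lemma~\ref{lem:dual}(i). Let $\psi$ be the function it provides, which depends only on $(w,\pi)$.

By~\eqref{eq:model}, both $\log\EE_S e^{\psi(S^\tau)}$ and $\log\EE_S e^{g_K(S^{u,m})}$ are $O(\gamma d_1)$. Apply~\eqref{eq:DV} with $\psi$ to the fall in $\D(\alpha,\bS)$, and with $g_K$ to the fall in $\D(\bS)$. By superadditivity, the deletion lowers~\eqref{eq:V} by at most
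\begin{equation} \label{eq:loss}
\sum_S \EE\big[F(S^\alpha) - \psi(S^\tau) - Cg_K(S^{u,m})\big] + O(\e b),
\end{equation}
where the sum is over the deleted stars.

Next we show that $g_K(S^{u,m})$ may be replaced by $\bar g_K(S^\tau)$. The function $\varphi_1 = \varphi_0 + \theta(\bar g_K - g_K)$ is $(1+2\gamma)L_2$-Lipschitz for the labelling $\rho = (u;\tau^1,m)$, and both are computed from $\G_{i+1}$ and independent randomness. By Jensen's inequality,
\[
E(\rho,\varphi_1) \le (1+2\gamma)E\big(\rho,\varphi_1/(1+2\gamma)\big) \le (1+2\gamma)E_{i+1} \le E(\tau,\varphi_0) + O(\gamma).
\]
By~\eqref{eq:model} and Lemma~\ref{lem:count}(c), $\log\EE_S e^{\varphi_1} \le \log\EE_S e^{\varphi_0} + 5\gamma d_1$. Subtracting and dividing by $\theta$, we find that each deleted star satisfies
\[
\EE\big[\bar g_K(S^\tau) - g_K(S^{u,m})\big] \le O(\e d_1).
\]

Finally we average over $K$. For each of the finitely many values of $(w,\pi,K)$, the function $\bar g_K/d_1$ is deterministic and bounded. The old stars outside $\G_i$ are exchangeable given $\G_i$, and the groups contain unboundedly many stars. So the averages of $\bar g_K(S^\tau)/d_1$ over the deleted group and over the first group differ by $o(1)$ in $L^2$. The averages over the first group are determined by $\G^*$, and $\pi$ approximates the law of $K$ given $\G^*$. We may therefore replace $\bar g_K$ by $\sum_K \pi(K)\bar g_K$ in the expectation, at a total cost of $O(\e b)$. By the choice of $\psi$, it follows that~\eqref{eq:loss} is at most
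\begin{equation} \label{eq:loss2}
b\,\EE\Theta_{d_1}(w,\pi) + O(\e b).
\end{equation}

\subsubsection{Adding the new group}

Now let $\psi$ be given by Lemma~\ref{lem:dual}(ii) for $(w,\pi)$ and size $d_2$, and define $g_K$ from this $\psi$. Draw the stars of the new group $\bS'$ independently, with density proportional to $e^{\psi(S^\tau)}$. By~\eqref{eq:model}, the normalizing constant is $e^{O(\gamma d_2)}$. So $\D(\alpha,\bS)$ increases by $\sum_{S \in \bS'}\EE\psi(S^\tau) + O(\e b)$.

\begin{claim} \label{cl:replica}
$\D(\bS' \mid \F^+) \le \sum_{S \in \bS'} \EE g_K(S^{u,m}) + O(\e b)$.
\end{claim}

\begin{proof}
Let $\kappa_\tau$ be the density of $\bS'$ given $(\F^+,\tau)$, let $\bar\kappa$ be its density given $\F^+$, and put $\Gamma(\bS') = \sum_{S \in \bS'} g_K(S^{u,m})$. Let $\tilde\tau$ be a conditionally independent copy of $\tau$ given $(\F^+,\bS')$. Given $\F^+$, the triple $(\tau,\tilde\tau,\bS')$ has density $\kappa_\tau\kappa_{\tilde\tau}/\bar\kappa$ with respect to two independent copies of $\tau$ and a reference group. Let $\Xi(\tau,\tilde\tau)$ be the integral of $\kappa_\tau\kappa_{\tilde\tau}e^{-\Gamma}$ over a reference group. Then $\EE[\bar\kappa e^{-\Gamma}/\Xi] = 1$, and Jensen's inequality gives
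\[
\D(\bS' \mid \F^+) = \EE\log\bar\kappa \le \EE\Gamma + \EE\log\Xi.
\]
The integral $\Xi$ factorizes over the stars, and $b^{-1}\log\Xi$ is bounded. So it is enough to show that, with probability $1-o(1)$,
\begin{equation} \label{eq:two}
\log\EE_S\exp\big(\psi(S^\tau) + \psi(S^{\tilde\tau}) - g_K(S^{u,m})\big) \le O(\gamma d_2).
\end{equation}

Let $v$ be the refinement of $u$ given by Lemma~\ref{lem:count}(b) for the marks $(\tau^1,\tilde\tau^1,m)$, and let $w'$ be the resulting profile. Divide $\Z$ into boundedly many cells according to $\tilde\tau^1$, $m$ and the $k$ labels under $v$. For each cell and each $a \in A$, consider the integral over the cell of $1_{\tau^1(z) = a} - \Pr(\tau^1(z) = a \mid \F)$. Let $Y$ consist of $\F^+$, $\bS'$, $\tilde\tau$, $v$ and the signs of these integrals. Then $\I(\tau;Y \mid \F) = o(N)$, because $b^{-1}\log\kappa_\tau$ is bounded, $\tilde\tau$ carries no further information about $\tau$, and the remaining data have entropy $o(b)$. By Lemma~\ref{lem:pin}, all the integrals are $o(1)$ in expected absolute value.

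Thus, with probability $1-o(1)$, the law of the first mark in $w'$ given everything else is on average within $O(\eta')$ of $m$. By symmetry, the same holds for the second mark. We also know that the profile of $(u;\tau^1,m)$ is within $O(\eta')$ of that of $(X,KX)$, so $m$ is on average within $O(\eta')$ of $K^*(\cdot \mid u_e,m)$. Hence $w'$ is within $\eta$ of a profile $w''$ in which, given the labels and $m$, the first two marks are independent with law $K^*(\cdot \mid u_e,m)$.

Under $\nu_{w''}$, averaging over the first two marks turns the exponential in~\eqref{eq:two} into $e^{g_K}$. By parts (a) and (b) of Lemma~\ref{lem:count}, the left side of~\eqref{eq:two} and $\log\EE_S e^{g_K(S^{u,m})}$ are therefore both within $2\gamma d_2$ of $\log\nu_{w''}(e^{g_K})$. The second of these quantities is $O(\gamma d_2)$ by~\eqref{eq:model}, which proves~\eqref{eq:two}.
\end{proof}

Condition on everything that precedes the choice of $\bS'$. By Jensen's inequality, \eqref{eq:model} and Lemma~\ref{lem:count}(c), the expectation of $\theta(g_K(S^{u,m}) - \bar g_K(S^\tau))$ for a new star is at most
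\[
\log\EE_S e^{\psi + \theta(g_K - \bar g_K)} - \log\EE_S e^{\psi} \le 5\gamma d_2.
\]
So we may replace $g_K$ by $\bar g_K$ in Claim~\ref{cl:replica}. Since $\bS'$ is independent of $K$ given $\G^*$, we may then replace $\bar g_K$ by $\sum_K\pi(K)\bar g_K$. Hence the new group raises~\eqref{eq:V} by at least
\begin{equation} \label{eq:gain}
\sum_{S \in \bS'}\EE P_\psi(S^\tau) - O(\e b) \ge b\,\EE\Theta_{d_2}(w,\pi) - O(\e b).
\end{equation}

The pair $(w,\pi)$ lies in a fixed finite set, so Corollary~\ref{cor:split} gives $\Theta_{d_1}(w,\pi) - \Theta_{d_2}(w,\pi) = o(1)$ uniformly. Comparing~\eqref{eq:loss2} and~\eqref{eq:gain}, we see that a step costs $O(\e b)$. A stage therefore lowers $\Psi$ by at most $O(\e r_id_1)$, and it reduces the total size of the stars by $O(\e r_id_1)$. After a bounded number of stages, the old stars have total size less than $\e N$. We delete them and adjust the number of new stars to $\lfloor N/d_2 \rfloor$, which changes $\Psi$ by $O(\e N)$. This proves Proposition~\ref{prop:stars}. \qed

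\section{Transference via planting} \label{sec:plant}

We now prove Theorem~\ref{thm:main}. Implied constants depend only on $H$, $q$, $f$ and $c$, unless indicated otherwise, and $o(1)$ refers to $n \to \infty$ with all other parameters fixed. Changing $n$ by less than $t$ changes the expectations below by $o(M)$. So we assume that $t$ divides $n$ and fix a partition of $[n]$ into $t$ equal \emph{blocks}.

Let $\V$ be a partition of $[n]$ into blocks and singletons. The model $G(\V)$ is the multigraph on $\V$ with an independent $\mathrm{Poisson}(p|x||y|)$ number of edges between each two parts $x$ and $y$. Each copy $J$ of $H$ is active, independently, with probability $\theta_J = \prod_{x \in V(J)}|x|^{1-\deg_J(x)}$. If all the parts are blocks, this is $B_{n,p,t}$. If all are singletons, it is a Poisson version of $G_{n,p}$. Adding an edge together with $j$ active copies changes $\log Z$ by $O(1+j)$.

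We use three consequences of our assumptions on $H$. First, $pn \ge n^{\Omega(1)}$, since $m_2(H)>1$. Second, every proper subgraph $J$ of $H$ with at least two edges satisfies
\begin{equation} \label{eq:super}
n^{v(J)-2}p^{e(J)-1} \ge n^{\Omega(1)},
\end{equation}
while $n^{v(H)-2}p^{e(H)-1} \to c^{e(H)-1}$. Third, deleting two adjacent vertices from $H$ leaves a connected graph. Otherwise $H$ would consist of two proper subgraphs glued along an edge, and one of them would have $2$-density at least $m_2(H)$.

If $J$ is a given set of edges forming a subgraph of $H$, then the expected number of active copies that consist of $J$ and random edges is
\begin{equation} \label{eq:ext}
O\Big(n^{v(H)-v(J)}p^{e(H)-e(J)}\prod_{x \in V(J)}|x|^{1-\deg_J(x)}\Big).
\end{equation}
This is $O(1)$ for non-empty $J$. It is $o(1)$ unless $J$ is a single edge or a whole copy of $H$ on singletons.

\begin{proposition} \label{prop:merge}
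Let $\delta_0>0$ be small, let $t$ be large in terms of $\delta_0$, and let $n$ be large in terms of $t$. Let $W$ be a union of blocks, of size $\delta n$ with $\delta_0 \le \delta \le 2\delta_0$. Suppose that $\V_1$ and $\V_2$ agree outside $W$, and that $\V_1$ divides $W$ into singletons while $\V_2$ divides it into blocks. Then
\[
|\EE\log Z(G(\V_1)) - \EE\log Z(G(\V_2))| = O(\delta^2M).
\]
\end{proposition}

\subsection{A counting lemma above the threshold}

We need a special case of the sparse counting lemma for graphs that need not be balanced. Its proof uses the idea, going back to~\cite{CG}, that the relevant dual functions can be estimated from a small sample.

\begin{lemma} \label{lem:sparse}
Let $F$ be a fixed graph all of whose subgraphs with at least two edges satisfy~\eqref{eq:super}, and let $e_0 \in E(F)$. Let $G$ be a multigraph on $[n]$ whose multiplicities $G(xy)$ are independent Poisson variables with means at most $p$. Let $G_e \subseteq G$ be arbitrary random submultigraphs, and let $w$ be a deterministic function from injections $x \colon V(F) \to [n]$ to $[0,1]$. Then
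\[
\EE\Big|\sum_x w(x)\big(G(x_{e_0}) - \EE G(x_{e_0})\big)\prod_{e \ne e_0}G_e(x_e)\Big| = o\big(n^{v(F)}p^{e(F)}\big).
\]
\end{lemma}

\begin{proof}
For an ordered pair $v$, let $\varphi(v)$ be the sum of $w(x)\prod_{e \ne e_0}G_e(x_e)$ over the injections with $x_{e_0} = v$, divided by $n^{v(F)-2}p^{e(F)-1}$. We must show that $\EE|\sum_v (G(v) - \EE G(v))\varphi(v)| = o(M)$. Define $\varphi^*(v) \ge \varphi(v)$ in the same way, with $w = 1$ and $G_e = G$. Let $\Omega(v)$ be the contribution to $\varphi^*(v)^2$ from pairs of injections that have an edge other than $v$ in common. Both $\varphi^*(v)$ and $\Omega(v)$ are independent of $G(v)$. We have $\EE\varphi^*(v) \le 1$ and, by~\eqref{eq:super}, $\mathrm{Var}\,\varphi^*(v) \le \EE\Omega(v) \le n^{-\xi}$ for some fixed $\xi>0$.

Keep each pair of vertices independently with probability $\beta = 1/\log^2 n$. Let $\varphi'(v)$ be $\beta^{1-e(F)}$ times the part of $\varphi(v)$ that comes from injections whose edges other than $e_0$ are all kept. Given the multigraphs, $\varphi'(v)$ has mean $\varphi(v)$ and variance at most $\beta^{-e(F)}\Omega(v)$. So replacing $\varphi$ by $\varphi'' = \min(\varphi',2)$ costs at most
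\[
2p\sum_v\EE\Big[\sqrt{\beta^{-e(F)}\Omega(v)} + \max(\varphi^*(v)-2,0)\Big] = o(M).
\]
The function $\varphi''$ is determined by the kept parts of the $G_e$, which have entropy $O(\beta M\log n) = o(M)$. Condition on these and on the sign of $\sum_v(G(v) - \EE G(v))\varphi''(v)$. For any fixed function with values in $[0,2]$, the logarithmic moment generating function of this sum at $\pm y$ is $O(y^2M)$ for $0<y \le 1$. By~\eqref{eq:DV}, the expected absolute value of the sum is at most $o(M)/y + O(yM)$. Now let $y \to 0$.
\end{proof}

We shall apply this to subgraphs of a \emph{book}, the graph obtained by gluing copies of $H$ along one edge $xy$ and then deleting that edge. Let us check that a subgraph $J$ of a book with at least two edges satisfies~\eqref{eq:super}. If $J$ contains $x$ and $y$, then its part in each copy, together with $xy$, is a subgraph of $H$, and so $n^{v(J)}p^{e(J)} = \Omega(n^2)$. Otherwise, $J$ is a union of proper subgraphs of $H$ that share at most one vertex, and the bound follows from~\eqref{eq:super} for these subgraphs and from $pn \ge n^{\Omega(1)}$. Splitting a vertex into several vertices preserves the bound.

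\subsection{Making the copies through $W$ independent}

Let $\V$ be $\V_1$ or $\V_2$. Call an edge \emph{outer} if neither end lies in $W$, and a \emph{spoke} if exactly one does. A \emph{placement} is an injection $J \colon V(H) \to \V$ that sends exactly one vertex into $W$. Write $|v| = |x||y|$ for a pair $v = xy$ of parts, and put
\[
\Lambda = 2e(H)(v(H)-2)c^{e(H)-1}/\aut(H), \qquad \iota(J) = p^{e(H)}\prod_{x \in V(J)}|x| \Big/ \aut(H),
\]
where $\aut(H)$ is the number of automorphisms of $H$. Then $\sum_J\iota(J) = O(\delta M)$. Since $1/t \le \delta$, each outer pair $v$ satisfies
\begin{equation} \label{eq:Lambda}
\sum_{J \colon v \in E(J)}\iota(J) = (1+O(\delta))\Lambda\delta p|v|.
\end{equation}

For $0 \le r \le 1$, we define a model $G_r$. It has the usual spokes, its outer edges have their usual intensities multiplied by $1 - (1-r)\Lambda\delta$, and it has no edges inside $W$. A copy $J$ formed by these edges is active with probability $\theta_J$ if it avoids $W$, with probability $r\theta_J$ if it has one vertex in $W$, and never otherwise.

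In addition, for each placement $J$ and each choice of spokes realizing its edges at $W$, the model contains a Poisson number of \emph{planted copies}, with mean $(1-r)\theta_J\prod_v p|v|/\aut(H)$. The product is over the outer pairs of $J$. A planted copy is active, and consists of the chosen spokes and its own new \emph{planted edges} at these pairs. We do not count planted edges as outer edges. A copy consisting of one planted edge and $e(H)-1$ outer edges is active with the usual probability, and planted edges lie in no other active copies.

\begin{lemma} \label{lem:plant}
For large $n$, $\EE\log Z(G(\V)) = \EE\log Z(G_0) + O(\delta^2M)$.
\end{lemma}

\begin{proof}
The model $G_1$ is obtained from $G(\V)$ by removing $O(\delta^2M)$ edges and active copies in expectation. So it suffices to show that the derivative of $\EE\log Z(G_r)$ is $O(\delta^2M)$, uniformly in $r$.

List the outer pairs of a placement $J$ as $v_1,v_2,\dots$, in an order inherited from $E(H)$. Let $J_j$ consist of the spokes of $J$ and $v_1,\dots,v_{j-1}$. We write $G_r + J_j$ for the model with these added as ordinary edges, which generate active and planted copies in the usual way. By Mecke's formula and the formula for differentiating with respect to a Poisson intensity (see~\cite{LP}), the derivative is the sum of three terms:
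\begin{itemize}
\item $\sum_J(1+O(\delta))\iota(J)$ times the expected change in $\log Z(G_r+J)$ when the copy $J$ is switched from inactive to active;
\item $-\sum_J\iota(J)$ times the expected change in $\log Z(G_r+J_1)$ when a copy is planted at $J$;
\item $\Lambda\delta\sum_v p|v|$ times the expected change in $\log Z(G_r)$ when an outer edge is added at $v$.
\end{itemize}
Consider the active copies in $G_r+J$, other than $J$, that contain some $v_j$ together with a spoke, a planted edge or another edge of $J$. By~\eqref{eq:ext}, their expected number is $O(\delta)$. Apart from these copies, planting a copy at $J$ is the same as adding $v_1,v_2,\dots$ and then activating $J$. Let $\nabla_v(G)$ be the change in $\log Z(G)$ caused by adding an edge at $v$ that forms copies with outer edges only, averaged over which of these copies are active. The two activation terms cancel up to $O(\delta^2M)$, and the derivative equals
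\begin{equation} \label{eq:deriv}
\Lambda\delta\sum_v p|v|\,\EE\nabla_v(G_r) - \sum_J\iota(J)\sum_j\EE\nabla_{v_j}(G_r+J_j) + O(\delta^2M).
\end{equation}
By~\eqref{eq:Lambda}, it remains to show that replacing $G_r+J_j$ by $G_r$ changes~\eqref{eq:deriv} by $o(M)$. We may fix $j$ and the vertex of $H$ that is sent into $W$.

A \emph{page} is a set of outer edges that forms a copy of $H$ with $v = v_j$. Let $\xi$ be the set of active pages, so that $\nabla_v$ is the mean of a set function $\varphi(\xi)$ that changes by $O(1)$ when one page is added. Write $\partial_B\varphi$ for the iterated difference of $\varphi$ with respect to the pages in a set $B$. Ordering the pages and telescoping $\ell$ times gives
\begin{equation} \label{eq:newton}
\varphi(\xi) = \sum_{B \subseteq \xi,\ |B|<\ell}\partial_B\varphi(\emptyset) + O\Big(2^\ell\binom{|\xi|}{\ell}\Big).
\end{equation}

Whether or not $J_j$ has been added, the expected number of $\ell$-sets of active pages that share no edges with each other or with $J_j$ is at most $O(1)^\ell/\ell!$, by~\eqref{eq:ext}. The other $\ell$-sets contribute $o(1)$. Indeed, choose their pages one at a time, and consider the first page that meets an earlier one or $J_j$. By~\eqref{eq:ext}, it contributes a factor $o(1)$ unless it lies on singletons and uses only earlier edges. In that case, since $H$ remains connected when the ends of an edge are deleted, two earlier pages, or an earlier page and $J_j$, share a singleton outside $v$. This costs a factor $O(1/n)$. So the error in~\eqref{eq:newton} has arbitrarily small expectation when $\ell$ is a large constant, and we need only consider sets $B$ with no shared edges.

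For $|B|<\ell$, Taylor's theorem shows that $\varphi(B) = \log\langle\Xi_B(\sigma)\rangle + o(1)$. Here $\langle\cdot\rangle$ is the average over colourings $\sigma$ of the model, with weights $\exp(Mf(s(\sigma)))$. The function $\Xi_B$ is bounded away from $0$ and $\infty$, and depends only on $\nabla f(s(\sigma))$ and the colours on $B$. Approximate the logarithm uniformly by a polynomial. Up to an arbitrarily small error, $\partial_B\varphi(\emptyset)$ becomes an average over boundedly many colourings $\sigma^1,\sigma^2,\dots$, drawn independently with these weights. The quantity averaged is a linear combination, with bounded coefficients that do not depend on $B$, of indicators that each edge of $B$ receives a prescribed sequence of colours.

By Mecke's formula, adding $J_j$ has the same effect on an expectation as multiplying by the product, over the pairs of $J_j$, of the number of edges at that pair divided by its mean. We must show that this product can be replaced by $1$. Give each outer edge and each spoke ends in $[n]$, chosen uniformly from its two parts. This produces a multigraph $G$ as in Lemma~\ref{lem:sparse}, and the colour sequences define submultigraphs $G_e$. Split the sum over $J$ and $B$ according to which vertices are mapped to blocks, and replace each such vertex by a separate vertex for each incident edge. Each resulting sum runs over maps from a fixed graph $F$ to $[n]$, where $F$ is obtained from a subgraph of a book by splitting vertices. The maps carry deterministic weights of size $O_{t,\ell}(Mn^{-v(F)}p^{-e(F)})$, and those that are not injective contribute $o(M)$. Applying Lemma~\ref{lem:sparse} to the edges of $J_j$, one at a time, completes the proof.
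\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Proposition~\ref{prop:merge}]
By Lemma~\ref{lem:plant}, we may compare the models $G_0$ for $\V_1$ and $\V_2$. Their outer edges, and the active copies among these, have the same law. We make three simplifications, each of which costs $O(\delta^2M)$.

First, write $s(\sigma) = s' + s''$, where $s'$ counts the outer edges and the copies formed by them. The number of other edges and active copies has mean $O(\delta M)$. Its second moment is $O(\delta^2M^2)$, since overlapping configurations contribute only $O(M)$ by~\eqref{eq:ext}. So we may replace $f(s'+s'')$ by $f(s') + \nabla f(s')\cdot s''$. Second, we round the coordinates of $\nabla f(s')$ to multiples of $\delta_0$. Third, we discard each planted copy, together with its planted edges, if these edges lie in more than $1/\delta_0$ active copies. This is affordable because that number of copies has bounded second moment, again by~\eqref{eq:ext}.

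Now condition on the outer edges and the active copies among them. Let $\X$ be the set of parts outside $W$, weighted by size. A part $z$ inside $W$ has a Poisson number of spokes, with mean $d = p|z|(1-\delta)n$, and their other ends are independent samples from $\X$. Fix a vertex of $H$, and consider the planted copies in which $z$ plays the role of this vertex. They are generated by a Poisson number of independent trials, each of which picks the required spokes uniformly and the remaining vertices from $\X$, and is void if the resulting map is not injective. When $z$ has $(1+o(1))d$ spokes, the definition of $G_0$ shows that the mean number of trials is $(1+o(1))\lambda_0d$, where
\[
\lambda_0 = c^{e(H)-1}(1-\delta)^{v(H)-2}/\aut(H)
\]
does not depend on $|z|$.

After changing $o(d)$ spokes and trials in expectation, the structure at $z$ is therefore a random star of size $\lfloor d \rfloor$, with $k = v(H)$ and a fixed integer $\lambda \ge v(H)c^{e(H)-1}$. Its vertices are the spokes, and its bonds are the trials, padded with void bonds. The variable $y \in \Y$ specifies the role of $z$ (or that the bond is void), the remaining vertices, and which copies through the planted edges are active. Unneeded coordinates of a tuple are ignored. The stars at different parts are independent.

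Each colouring of the outer edges defines a labelling $\alpha$. The map $\alpha^0$ is constant and records the rounded gradient. The map $\alpha^1$ records whether a bond is void or discarded and, if it is neither, the role of $z$ and the colours on the active copies through each planted edge. The alphabets depend on $\delta_0$ but not on $t$ or $n$. Summing over the colours of its planted edges gives each bond a positive weight that depends only on its mark, its labels and the colours of its spokes. Summing next over the colours of the spokes gives $\exp F(S^\alpha)$ for each star, where $F$ has the form~\eqref{eq:F} with a linear function in the exponent.

Thus $\log Z(G_0)$ becomes a term depending only on the outer edges plus $\log Z(\bS)$, where $\varrho$ weights each outer colouring in proportion to $\exp(Mf(s'))$. The data $\X$, $\Y$, $\varrho$ and $F$ are the same for $\V_1$ and $\V_2$. So is the total size of the stars, which is $N = p\delta(1-\delta)n^2$ up to $o(N)$. The individual sizes are $d_1 = \lfloor p(1-\delta)n \rfloor$ and $d_2 = \lfloor N/(\delta t) \rfloor$. Both tend to infinity, and $d_1,|\X| \le n = o(N)$. If $t$ is large, Proposition~\ref{prop:stars} shows that the two expectations differ by at most $\delta_0N = O(\delta^2M)$.
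\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First fix $t \ge v(H)$. After changing $o(M)$ edges and copies in expectation, $B_{n,p,t}$ is a marked hypergraph with law $\nu_w$ for a fixed positive profile $w$. Its $d = \lfloor (1-1/t)M \rfloor$ vertices are the edges of the multigraph, labelled by uniformly random pairs of blocks, and $k = e(H)$. A bond represents an active copy if its labels form a copy of $H$ and its mark, an independent biased bit, equals $1$. This is possible because $(t/n)^{2e(H)-v(H)}d^{e(H)-1}$ tends to a positive constant. Up to $o(M)$, the function $\log Z$ has the form~\eqref{eq:F}. Apply Corollary~\ref{cor:split} with the identity channel and weight $C$. By the Gibbs variational principle and Azuma's inequality,
\[
d\Theta_d = (1+C)\log\nu_w\big(e^{F/(1+C)}\big) = \nu_w(F) + O_t(d/C).
\]
As $C$ is arbitrary, $\frac1M\EE\log Z(B_{n,p,t})$ converges to a limit $\Phi_t$.

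Next fix a small $\delta_0$ and a large $t$. Divide the blocks into batches, each covering between $\delta_0n$ and $2\delta_0n$ vertices. Starting from the partition into singletons, merge one batch at a time. By Proposition~\ref{prop:merge}, the total change in $\EE\log Z$ is $O(\delta_0M)$. The initial model can be coupled with $G_{n,p}$ so that they differ in $O(pM)$ edges and copies in expectation. Hence the upper and lower limits of $\frac1M\EE\log Z(G_{n,p})$ are both within $O(\delta_0)$ of $\Phi_t$, for all large $t$. Letting $\delta_0 \to 0$, we see that these limits coincide and that $\Phi_t$ converges to their common value.

Finally, the number of copies of $H$ through a given edge has bounded second moment. The Efron--Stein inequality therefore gives $\mathrm{Var}\log Z(G_{n,p}) = O(M)$, and convergence in probability follows.
\end{proof}

\section{Applications}

Write $G = G_{n,p}$, and recall that $e(G)/M \to 1$ in probability. Applying Theorem~\ref{thm:main} to $\beta f$ and letting $\beta \to \infty$ shows that
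\begin{equation} \label{eq:max}
\max_\sigma f(s(\sigma)) \text{ converges in probability to a constant}
\end{equation}
for every smooth $f$, since there are only $q^{e(G)}$ colourings. Let $\deg(e)$ be the number of copies of $H$ in $G$ that contain the edge $e$. By~\eqref{eq:ext}, $\EE\sum_e\deg(e)^2 = O(M)$.

\subsection{Tur\'an's theorem}

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
We may make any subgraph $H$-free by deleting one edge from each copy of $H$. So $\ex(G,H)$ is the maximum, over red/blue colourings, of the number of red edges minus the number of red copies. By~\eqref{eq:max}, the limit $\pi_H(c)$ exists. There are $\Theta(M)$ copies of $H$ a.a.s., and $O(M)$ pairs of copies sharing an edge in expectation. So with probability bounded away from zero there are $\Omega(M)$ edge-disjoint copies, and hence $\pi_H(c)<1$.

Let $G'$ be a largest $H$-free subgraph of $G$, and keep each edge of $G$ with probability $\rho \in (0,1)$. If $\Delta$ is a large constant, then in expectation $\Omega(M)$ edges outside $G'$ have $\deg(e) \le \Delta$. With probability at least $\rho(1-\rho)^{\Delta e(H)}$, such an edge is kept and lies in no surviving copy of $H$. All these edges can be added to the surviving part of $G'$. Thus
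\[
\EE\,\ex(G_{n,\rho p},H) \ge \rho\,\EE\,\ex(G,H) + \Omega(M),
\]
which says that $\pi_H(\rho c) > \pi_H(c)$. On the other hand, $c\pi_H(c)$ is non-decreasing, because $\ex(\cdot,H)$ is monotone. Together, these facts show that $\pi_H$ is continuous and strictly decreasing.

Every graph has a $(\chi(H)-1)$-partite subgraph containing at least a proportion $1 - \frac{1}{\chi(H)-1}$ of its edges. With Theorem~\ref{thm:known}, this shows that $\pi_H(c)$ tends to $1 - \frac{1}{\chi(H)-1}$ as $c \to \infty$ and to $1$ as $c \to 0$. We may therefore define $c^*$ by $\pi_H(c^*) = 1 - \frac{1}{\chi(H)-1} + \e$. To verify the last assertion, pass to a subsequence on which $pn^{1/m_2(H)}$ converges in $[0,\infty]$. If the limit is $0$ or $\infty$, apply Theorem~\ref{thm:known}. Otherwise, apply what we have just proved.
\end{proof}

\subsection{Supersaturation, enumeration and Ramsey multiplicity}

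\begin{proof}[Proof of Theorem~\ref{thm:apps}]
In a red/blue colouring, let $xM$ and $yM$ be the numbers of red edges and red copies. For (i), apply~\eqref{eq:max} to $f = -y - \beta\sqrt{\beta^{-4} + (x-\rho)^2}$. Write $\sum_e\deg(e)^2 = TM$, so that $T$ is bounded in probability. By the Cauchy--Schwarz inequality, any $\e M$ edges lie in at most $\sqrt{\e T}M$ copies. It follows that $-\max_\sigma f$ is within $O((1+T)/\beta) + o(1)$ of the normalized minimum in (i). Now let $\beta \to \infty$.

For (ii), apply Theorem~\ref{thm:main} to $f = -\beta y$. Then $Z(G)$ is at least the number of $H$-free subgraphs. The colourings with $y>1/\beta$ contribute at most $2^{e(G)}e^{-M}$, which is a.a.s.\ less than $1$. In every other colouring, the red graph is within $M/\beta$ edges of an $H$-free subgraph. So the two logarithms differ by $O(M\beta^{-1}\log\beta)$, and again we let $\beta \to \infty$.

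Part (iii) is a case of~\eqref{eq:max} with $f$ linear. Its limit, multiplied by $c$, is non-decreasing in $c$. By the theorem of R\"odl and Ruci\'nski~\cite{RR}, for small $c$ there is a.a.s.\ a colouring with no monochromatic copy of $H$, while for large $c$ a.a.s.\ every colouring has $\Omega(n^{v(H)}p^{e(H)})$ of them. So we may take $c_{H,r}$ to be the supremum of the values of $c$ for which the limit is zero.
\end{proof}

\section{Concluding remarks}

\subsection{The Ramsey property}

For $c>c_{H,r}$, Theorem~\ref{thm:apps} shows that a.a.s.\ every $r$-colouring of $G_{n,p}$ has a monochromatic copy of $H$. For $c<c_{H,r}$, it gives only a colouring with $o(M)$ monochromatic copies. It is natural to expect that $c_{H,r}n^{-1/m_2(H)}$ is the threshold for the Ramsey property itself, but we have not proved this.

\subsection{Other graphs and hypergraphs}

Strict balance is used in Section~\ref{sec:plant} to ensure that two copies of $H$ rarely share more than one edge. Without it, the copies through a vertex form overlapping clusters, and a more elaborate notion of star would be needed. For hypergraphs, the edges at a vertex have a geometry of their own, which suggests an induction on the uniformity. We expect Theorem~\ref{thm:turan} to extend in both directions, but make no claim here.

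\subsection{The function $\pi_H$}

Our argument gives no useful rate of convergence. It would be interesting to know whether $\pi_H$ has a point of non-analyticity at which the largest $H$-free subgraphs begin to correlate with a vertex partition. Kwan and Pham~\cite{KP} located a transition of this kind for the probability of being triangle-free.

\end{document}
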